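# A superdiffusive invariance principle for random walks on six-vertex and domino flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nearest-neighbour walks on $\mathbb Z^2$ in a divergence-free random environment whose stream function has logarithmic variance. Assuming lattice symmetry, moment bounds and scale-invariant mixing, we prove an invariance principle with a diverging diffusivity. The diffusivity at time $t$ is asymptotic to the standard deviation of the stream function on scale $\sqrt t$. The assumptions hold for the six-vertex model at its free-fermion point and for uniform domino tilings. In particular, the walk that follows the six-vertex arrows has mean square displacement $(4/\pi+o(1))\,t\sqrt{\log t}$. Earlier sharp results required a Gaussian stream function, or one that is a sum of independent finite-range fields.

## 1 Introduction

A walk in a stationary incompressible random flow is diffusive when the flow has a square-integrable stream function [KT17]. The flows produced by critical planar lattice models narrowly miss this condition, because their stream functions are height functions with logarithmic variance. The aim of this article is to determine the large-scale behaviour of the walk in such environments.

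### 1.1 Physical motivation

Consider the operator $\nabla\cdot(\sigma+\psi J)\nabla$ in the plane, where $J(p_1,p_2)=(p_2,-p_1)$ and $\psi$ is an isotropic field of variance $V\ll\sigma^2$. Second-order perturbation theory gives the effective diffusivity $\sigma+V/(2\sigma)$, so that
$$\sigma^2\longmapsto\sigma^2+V.\tag{1.1}$$
Adding the scales of the stream function one at a time suggests that the squared diffusivity equals the total variance of the scales explored. For a logarithmically correlated field, this predicts a mean square displacement of order $t\sqrt{\log t}$ [BG90, TV12].

Nothing in this heuristic is Gaussian, so it should apply to the six-vertex and dimer flows, which appear among the examples in [KT17, Tót18]. For these we are not aware of a previous proof even of superdiffusivity.

### 1.2 The model and main results

An *environment* is a random family, with law $\mathbb P$, of nearest-neighbour rates $c(x,y)\in[0,C_0]$ on $\mathbb Z^2$ such that
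$$s_{xy}:=\tfrac12\big(c(x,y)+c(y,x)\big)\ge C_0^{-1},\qquad \sum_y c(x,y)=\sum_y c(y,x).$$
The second condition provides a *height function* $h$ on faces, unique up to a constant, with
$$c(x,y)-c(y,x)=h(\text{face right of }\vec{xy})-h(\text{face left of }\vec{xy}).$$
We view $h$ as a function on $\mathbb R^2$ that is constant on half-open faces, and set
$$\sigma(\tau)^2:=\tfrac12\,\mathbb E\big[(h(\sqrt\tau e_1)-h(0))^2\big].$$
The walk $X$ starts at $0$ and has generator $Lf(x)=\sum_yc(x,y)(f(y)-f(x))$. We write $E^c$ for its expectation in a fixed environment, and $\|\cdot\|_k$ for the norm of $L^k(\mathbb P)$.

**Assumption 1.1** (On the environment).

- **(A1)** $\mathbb P$ is invariant under translations by $2\mathbb Z^2$ and under the eight lattice symmetries fixing $0$. The increments of $h$ are centred.
- **(A2)** For $\varphi\in C_c^\infty(\mathbb R^2)$ with $\int\varphi=0$ and $k<\infty$, we have $\sup_{R\ge1,\,z}\|\int h(z+Ry)\varphi(y)\,dy\|_k<\infty$.
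- **(A3)** There are $C,\kappa>0$ with the following property. If events $A,B$ are determined by the rates in two discs of radius $\ell\ge1$ whose centres are at distance $R$, then $|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|\le C(\ell/R)^\kappa$.
- **(A4)** $\liminf_{\tau\to\infty}\sigma(\tau)^2/\log\tau>0$.

**Theorem 1.2.** *Under Assumption 1.1, $\sigma(\tau)\asymp\sqrt{\log\tau}$ and*
$$\mathbb E E^c|X_\tau|^2\sim4\tau\sigma(\tau)\qquad\text{as }\tau\to\infty.$$
*Moreover, let $B$ be a standard planar Brownian motion. For every bounded continuous $F$ on $D([0,1],\mathbb R^2)$,*
$$E^c\Big[F\Big(X_{\tau\,\cdot}\big/\sqrt{2\tau\sigma(\tau)}\Big)\Big]\longrightarrow E[F(B)]\qquad\text{in }\mathbb P\text{-probability}.$$

We apply this to two models.

- *The six-vertex walk.* Orient the edges of $\mathbb Z^2$ according to the six-vertex model with weights $(1,1,\sqrt2)$, taken as the limit of the measures on tori. The walk jumps along each of the two outgoing arrows at rate $1$.
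- *The domino walk.* Colour $\mathbb Z^2$ as a chessboard and sample a perfect matching from the measure of maximal entropy. From a white site the walk jumps to its partner at rate $3$. From a black site it jumps to each of the three other neighbours at rate $1$.

**Theorem 1.3.** *Both environments satisfy Assumption 1.1, with $\sigma(\tau)\sim\frac1\pi\sqrt{\log\tau}$ for the six-vertex walk and $\sigma(\tau)\sim\frac2\pi\sqrt{\log\tau}$ for the domino walk. Both walks therefore obey the invariance principle of Theorem 1.2, and their mean square displacements are respectively*
$$\Big(\frac4\pi+o(1)\Big)\,t\sqrt{\log t}\qquad\text{and}\qquad\Big(\frac8\pi+o(1)\Big)\,t\sqrt{\log t}.$$

### 1.3 Discussion of the results

Theorem 1.2 confirms (1.1) at fixed coupling. The conductances $s$ disappear from the limit, and the law of $h$ enters only through one second moment. We do not assume that $h$ has a scaling limit, or that its scales are independent.

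There are two limitations. First, the quenched statement holds in probability, and we prove neither an almost sure version nor a rate. Second, we verify Assumption 1.1 for the six-vertex model only at the free-fermion point. For square ice, logarithmic variance is known [DHLRR22] and we expect (A2) and (A3) to follow from crossing estimates, but we make no claim for that model.

### 1.4 Comparison with earlier work

- *Universality at the critical dimension.* Superdiffusive central limit theorems are known for the two-dimensional stochastic Burgers equation [CMT25] and for asymmetric exclusion [Mou26]. Cannizzaro, Klose and Moulard [CKM26] treat a general nonlinearity. They test the generator on an ansatz truncated in degree and in frequency, which sees the microscopic model only through a second-order average. The remainder is estimated in $H^{-1}$ by the Itô trick, which requires only stationarity. We use this trick in Section 4.4, and our ansatz in Section 4.2 is similarly truncated, for a non-Gaussian law instead of a non-quadratic flux.

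- *Critical incompressible flows.* For Brownian motion in the curl of the Gaussian free field, superdiffusivity was proved in [TV12]. The order $t\sqrt{\log t}$ was obtained up to $\log\log$ factors in [CHT22], and without them in [CMOW25]. Armstrong, Bou-Rabee and Kuusi [ABK24] found the constant and proved an almost sure invariance principle. Their result is stronger than ours where it applies, but it needs a decomposition into independent finite-range fields, which is not known for our examples. Manhattan lattices [LTV18, Ngu26] are also built from independent variables.

- *Coarse-graining.* In place of a Wiener chaos decomposition, we use the variational principle of [CG94, FP94] in the finite-volume form of [AK24, ABK24]. Lemma 3.1 is a lattice version of facts from those works. Deducing homogenisation from near-additivity is an idea of [AS16], developed in [AK24].

### Organisation of the article

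Section 2 derives multiscale estimates on $h$. Section 3 writes $L$ in divergence form and defines the coarse-grained energies. Theorem 1.2 is proved in Section 4, and Theorem 1.3 in Appendix A.

## 2 Preliminaries

Constants in $\lesssim$ may depend on $\mathbb P$, on moment exponents and on fixed test functions. The exponent $\kappa>0$ may change from line to line.

Put $\varphi_j=4^{-j}\varphi(2^{-j}\cdot)$. Fix a smooth radial probability density $\rho$ supported in $\{|x|\le1/2\}$, and let
$$h_j=h*\rho_j,\qquad v_n=\mathbb E[(h_0(0)-h_n(0))^2].$$
The difference $h-h_0$ is bounded. A *level-$n$ square* is a translate of $Q_n=[0,2^n]^2$ by an element of $2^n\mathbb Z^2$. For such a square $Q$, let $\bar h_Q$ be the value of $h_n$ at its centre.

**Lemma 2.1.** *Let $A$ be determined by the rates in a disc of radius $\ell$, and let $A_y$ be its translate by $y$. Let $b\le\ell$ be even. Let $D$ consist of the points of $b\mathbb Z^2$ in a square or right isosceles triangle of diameter $R\ge10\ell$. Then, for $k\ge2$,*
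$$\big\|\operatorname{avg}_{y\in D}A_y-\mathbb EA\big\|_k\lesssim(\ell/R)^\kappa\|A\|_{2k}.$$

*Proof.* By (A3) and Davydov's covariance inequality, $|\mathrm{Cov}(A_y,A_{y'})|\lesssim(\ell/|y-y'|)^\kappa\|A\|_4^2$. Only a proportion $O(\ell/R)$ of the pairs are within distance $\sqrt{\ell R}$. This proves the case $k=2$, and interpolation with $L^{2k}$ gives the rest. ∎

**Lemma 2.2.** *Assume (A1)–(A3), and let $\varphi$ be as in (A2). For $m\ge1$ and $0\le j\le n$,*
$$\Big\|\sum_{i=n}^{n+m-1}h*\varphi_i(z)\Big\|_k\lesssim\sqrt m,\tag{2.1}$$
$$\|h_j(z)-h_n(z')\|_k\lesssim\sqrt{n-j}+2^{-n}|z-z'|,\tag{2.2}$$
$$\mathbb E[(h_j(0)-h_n(0))^2]=v_n-v_j+O(1),\tag{2.3}$$
$$\mathbb E[(h(x)-h(0))^2]=2v_n+O(\sqrt{n+1})\quad\text{if }2^n\le|x|\le2^{n+1}.\tag{2.4}$$

*Proof.* Write $\xi_i=h*\varphi_i$. For $i_1\le\dots\le i_k$ and $1\le a<k$, put $A=\prod_{l\le a}\xi_{i_l}(z)$ and $B=\prod_{l>a}\xi_{i_l}(z')$. We claim that
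$$|\mathrm{Cov}(A,B)|\lesssim2^{-\kappa(i_{a+1}-i_a)}.\tag{2.5}$$
Translate both variables by $y\in2\mathbb Z^2\cap[0,R]^2$, where $R=2^{(i_a+i_{a+1})/2}$, and average over $y$. By (A2) applied to $\nabla\varphi$, we have $\|B_y-B\|_2\lesssim R2^{-i_{a+1}}$. By Lemma 2.1, the average of $A_y$ is within $C(2^{i_a}/R)^\kappa$ of $\mathbb EA$ in $L^2$. This proves (2.5).

Let $S_k$ be the sum of $|\mathbb E\prod_l\xi_{i_l}(z)|$ over non-decreasing $k$-tuples in $[n,n+m)$. Split each tuple at its largest gap. At most $m(d+1)^{k-1}$ tuples have largest gap $d$, so (2.5) yields
$$S_k\le\sum_{a=1}^{k-1}S_aS_{k-a}+Cm.$$
Since $S_1=0$, induction gives $S_k\lesssim m^{k/2}$, which is (2.1).

From now on take $\varphi=\rho_0-\rho_1$, so that $\xi_i=h_i-h_{i+1}$. Then (2.2) follows from (2.1) and from (A2) applied to $\nabla\rho$. The case $k=2$ of (2.5) gives (2.3).

For (2.4) we may assume $x\in2\mathbb Z^2$. Up to an error bounded in $L^2$, the difference $h(x)-h(0)$ equals $\sum_{i<n}(\xi_i(x)-\xi_i(0))$. The covariance of $\xi_i(x)$ and $\xi_j(0)$ is $O(2^{-\kappa|i-j|})$ by (2.5), and $O(2^{-\kappa(n-i\vee j)})$ by (A3). These covariances therefore have a bounded sum. ∎

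With (A4), it follows that
$$v_n\asymp n,\qquad |v_n-v_j|\lesssim1+n-j,\qquad\sigma(\tau)^2\sim v_n\ \text{ when }4^n\asymp\tau.\tag{2.6}$$

## 3 Analysis of the microscopic generator

### 3.1 Divergence form

Cut each face into four squares of side $1/2$, called *corners*. Each corner touches one horizontal and one vertical lattice edge. A *vector field* is an $\mathbb R^2$-valued function that is constant on corners.

For $f:\mathbb Z^2\to\mathbb R$, let $\nabla f$ on a corner be the vector of increments of $f$ along these two edges, in the positive coordinate directions. Let $s$ be the diagonal matrix of their conductances.

Two opposite corners carry the gradients of the piecewise affine interpolation of $f$ on a triangulation of the face. Stokes' theorem therefore gives, on each face $F$,
$$\int_F\nabla g\cdot J\nabla f=\oint_{\partial F}g\,df,\tag{3.1}$$
where $f$ and $g$ are interpolated linearly along edges. Multiplying by $h(F)$ and summing, we get for finitely supported $g$
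$$-\sum_xg\,Lf=\int\nabla g\cdot(s+hJ)\nabla f.$$
Thus $Lf=\operatorname{div}((s+hJ)\nabla f)$, where $\operatorname{div}=-\nabla^*$.

For a square $Q$, write $\langle\cdot\rangle_Q$ for the spatial mean. Let $\mathcal P$ be the space of gradients on $Q$, and $\mathcal P_0$ the gradients of functions vanishing on $\partial Q$. Put $\mathcal S=\mathcal P_0^\perp$ and $\mathcal S_0=\mathcal P^\perp$.

Constants belong to $\mathcal P\cap\mathcal S$, and $J\mathcal P_0\subset\mathcal S_0$ by (3.1). Restriction to a subsquare preserves $\mathcal P$ and $\mathcal S$. Extension by zero preserves $\mathcal P_0$ and $\mathcal S_0$.

### 3.2 The coarse-grained energy

For $b\in\mathbb R$ and a pair of vector fields $Y=(\mathbf e,\mathbf g)$, define the symmetric matrix field $\mathbf a_b$ by
$$Y\cdot\mathbf a_bY=\mathbf e\cdot s\mathbf e+|s^{-1/2}(\mathbf g-(h-b)J\mathbf e)|^2.$$
For $z=(p,q)\in\mathbb R^4$, set
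$$\mathbf A_b(Q)[z]=\min\{\langle Y\cdot\mathbf a_bY\rangle_Q:\ Y\in z+\mathcal P_0\times\mathcal S_0\},\qquad\mathbf A(Q)=\mathbf A_{\bar h_Q}(Q).$$
We identify these quadratic forms with their matrices. The form $\mathbf A(Q)$ depends only on the rates in $Q$.

If an admissible $Y$ is constant on a subsquare, it remains admissible when replaced there by the minimiser with that constant as data. We call this operation *gluing*.

Let $\mathsf S(\mathbf e,\mathbf g)=(\mathbf g,\mathbf e)$. The maps $(\mathbf e,\mathbf g)\mapsto(\mathbf e,\mathbf g-(h-b)J\mathbf e)$ and $\operatorname{diag}(s,s^{-1})$ both preserve $\mathbf e\cdot\mathbf g$, as do their transposes. Hence $\mathbf a_b\mathsf S\mathbf a_b=\mathsf S$. Consequently $Y^*:=\mathsf S\mathbf a_bY$ satisfies, pointwise,
$$Y^*\cdot\mathbf a_bY^*=Y\cdot\mathbf a_bY,\qquad Y^*\cdot\mathsf SY^*=Y\cdot\mathsf SY.\tag{3.2}$$

**Lemma 3.1.** *Let $Q$ have level $n$, and let $Y=(\mathbf e,\mathbf g)$ be the minimiser for $\mathbf A_b(Q)[p,q]$.*

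1. $\mathbf A_b(Q)[p,q]=\mathbf A(Q)[p,\,q-(\bar h_Q-b)Jp]$.
2. *We have $\langle\mathbf e\cdot\mathbf g\rangle_Q=p\cdot q$ and $\mathbf A_b(Q)[p,q]\ge2|p\cdot q|$. Moreover,*
$$\mathbf A_b(Q)[p,q]-2p\cdot q=\big\langle|s^{-1/2}((s+(h-b)J)\mathbf e-\mathbf g)|^2\big\rangle_Q.$$
3. *$\mathbf A(Q)[0,q]\lesssim|q|^2$ deterministically, and $\|\mathbf A(Q)[p,q]\|_k\lesssim(n+1)|p|^2+|q|^2$.*
4. *Every $Z\in\mathcal P\times\mathcal S$ satisfies $|\langle Z\rangle_Q\cdot\mathsf Sz|^2\le\mathbf A_b(Q)[z]\,\langle Z\cdot\mathbf a_bZ\rangle_Q$.*
5. *$Y^*\in\mathcal P\times\mathcal S$ and $\langle Y^*\rangle_Q=\mathsf S\mathbf A_b(Q)z$.*

*Proof.* For (1), replace $\mathbf g$ by $\mathbf g-(\bar h_Q-b)J\mathbf e$ and use $J\mathcal P_0\subset\mathcal S_0$. Item (2) follows from orthogonality and completing the square. For (3), take the constant competitor and use (2.2).

For (4), orthogonality gives $\langle Z\rangle_Q\cdot\mathsf Sz=\langle Z\cdot\mathsf SY\rangle_Q$. Apply Cauchy–Schwarz, using $\mathsf S\mathbf a_b^{-1}\mathsf S=\mathbf a_b$.

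The Euler–Lagrange equation reads $\mathbf a_bY\perp\mathcal P_0\times\mathcal S_0$, which is the first part of (5). Pairing $\mathbf a_bY$ with the minimiser for other data gives the second. ∎

For $n\ge2$, the symmetries in (A1) force each $2\times2$ block of $\mathbb E\mathbf A(Q_n)$ to be scalar. We may therefore write
$$\mathbb E\mathbf A(Q_n)[p,q]=U_n|p|^2+W_n|q|^2+2\alpha_n\,p\cdot q.$$
Set
$$\theta_n=\sqrt{U_nW_n},\qquad\sigma_n=\sqrt{U_n/W_n}.$$
Lemma 3.1(2) gives
$$\theta_n\ge1+|\alpha_n|.\tag{3.3}$$

## 4 Proof of the main result

### 4.1 Main ideas and roadmap

The numbers $U_n$ and $1/W_n$ are upper and lower estimates of the diffusivity on scale $2^n$. There are three things to do.

- **(I) Growth.** We show that $\sigma_n^2\sim v_n$. A band of scales is added through an ansatz that is linear in $h$ and omits the frequencies at both ends of the band. This truncation lets mixing replace independence (Section 4.2).
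- **(II) Matching.** The ansatz preserves $\theta_n$ up to summable errors but cannot reduce it. Convergence of $\theta_n$ does, however, force near-additivity, and a div–curl argument then gives $\theta_n\to1$ (Section 4.3).
- **(III) Remainder.** Once $\theta_n\to1$, the minimisers provide coordinates that are harmonic up to an error small in $H^{-1}$. The Itô trick removes this error (Section 4.4).

Throughout, $r=\lceil\Lambda\log n\rceil$. The constant $\Lambda$ is so large that each of the finitely many errors of the form $n^C2^{-\kappa r}$ below is $O(1/n)$.

### 4.2 The truncated ansatz

**Proposition 4.1.** *Fix $K\ge1$ and let $n$ be large. Suppose that $K^{-1}\sqrt n\le\sigma\le K\sqrt n$, $U_n\le\theta\sigma$ and $W_n\le\theta/\sigma$. For $0\le m\le2n^{3/4}$, put $\tilde\sigma^2=\sigma^2+v_{n+m}-v_n$. Then, with $C=C(K)$,*
$$U_{n+m}\le(1+Cn^{-2/5})\,\theta\tilde\sigma,\qquad W_{n+m}\le(1+Cn^{-2/5})\,\theta/\tilde\sigma.$$

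*Proof.* By (3.3), $\theta\ge1$. Put $N=n+m$, $Q=Q_N$ and $|(p,q)|_\sigma^2=\sigma|p|^2+\sigma^{-1}|q|^2$. Let $z=(p,q)$ be either $(\sigma^{-1/2}e_1,0)$ or $(0,\sigma^{1/2}e_1)$. We must show that
$$\mathbb E\mathbf A(Q)[z]\le(1+Cn^{-2/5})\,\theta\,(\tilde\sigma/\sigma)^{\pm1},\tag{4.1}$$
with the upper sign in the first case. Suppose first that $m>4r$.

*Step 1: the ansatz.* Since $\rho_0-\rho_1$ is radial with integral zero, it equals $\Delta\Gamma$ for a radial $\Gamma\in C_c^\infty$. Define
$$\Psi=\sum_{j=n+2r}^{N-2r-1}2^j\,h*(\nabla\Gamma)_j,\qquad H=\nabla\Psi,\qquad\psi=\operatorname{tr}H=h_{n+2r}-h_{N-2r}.$$
The matrix $H$ is symmetric. By (A2) and (2.1), at every point,
$$\|\Psi\|_k\lesssim2^{N-2r},\qquad\|H\|_k\lesssim\sqrt m,\qquad\|\nabla H\|_k\lesssim2^{-n-2r}.\tag{4.2}$$

Let $V=\mathbb E\langle\psi^2\rangle_Q$. By periodicity, (2.3), (2.6) and (4.2), we have $V=v_N-v_n+O(r)$.

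Since $\det H$ is the divergence of a field that is periodic in law, $\mathbb E\langle\det H\rangle_Q=0$. The identity $H^2=\psi H-(\det H)I$ and invariance under quarter turns then give
$$\mathbb E\langle H^2\rangle_Q=\mathbb E\langle\psi H\rangle_Q=\tfrac12VI.\tag{4.3}$$

Set $u=\sigma^{-2}J^Tq\cdot\Psi$ and $w=p\cdot\Psi$, and let
$$P=p+\nabla u,\qquad G=q+J\nabla w,\qquad Z=(P,\,G-\psi JP).$$
In the first case $Z=(p,-HJp)$, because $\psi I-H=J^THJ$. In the second case
$$Z=(\sigma^{-2}HJ^Tq,\ q-\sigma^{-2}\psi JHJ^Tq).$$
Expanding with (4.2) and (4.3), we obtain
$$\mathbb E\langle|Z|_\sigma^2\rangle_Q=1\pm\frac V{2\sigma^2}+O(m^2/n^2)=(\tilde\sigma/\sigma)^{\pm1}+O(n^{-1/2}).\tag{4.4}$$

*Step 2: discretisation.* Cut each level-$(n+r)$ square in $Q$ into two triangles $T$. Let $\eta$ be a smooth cut-off that vanishes on $\partial Q$, equals $1$ at distance at least $2^{N-r}$ from $\partial Q$, and satisfies $|\nabla\eta|\lesssim2^{r-N}$.

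Let $\hat u,\hat w$ be the piecewise affine interpolants of $\eta u,\eta w$, and let $\psi_T$ be the value of $\psi$ at a vertex of $T$. Put
$$P_T=p+\nabla\hat u|_T,\qquad G_T=q+J\nabla\hat w|_T,\qquad Z_T=(P_T,\,G_T-\psi_TJP_T).$$
Each component of $\nabla\hat u|_T$ is the mean of a derivative of $\eta u$ along a side of $T$, and likewise for $\hat w$. Thus (4.2) gives $\|P_T\|_k\lesssim\sigma^{-1/2}$ and $\|Z_T\|_k\lesssim n$.

It also gives $\|Z_T-Z(x)\|_k\lesssim n2^{-r}$ for $x\in T$, except on a proportion $O(2^{-r})$ of triangles near $\partial Q$. Hence (4.4) also holds for $\mathbb E\operatorname{avg}_T|Z_T|_\sigma^2$. Since $\hat u$ and $\hat w$ vanish on $\partial Q$,
$$\operatorname{avg}_TP_T\cdot G_T=p\cdot q=0.\tag{4.5}$$

*Step 3: gluing.* Restrict $\hat u$ and $\hat w$ to $\mathbb Z^2$. The pair $(p+\nabla\hat u,\,q+J\nabla\hat w)$ is admissible for $\mathbf A(Q)[z]$.

The level-$n$ squares crossed by a diagonal form a proportion $2^{-r}$ of all level-$n$ squares. They contribute $O(n^C2^{-r})$ to the expected energy. In every other level-$n$ square $Q'\subset T$, we glue in the minimiser. By Lemma 3.1(1), its energy is
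$$\mathbf A(Q')\big[Z_T-\delta_{Q'}(0,JP_T)\big],\qquad\delta_{Q'}=\bar h_{Q'}-\bar h_Q-\psi_T.$$
The variable $\delta_{Q'}$ contains the omitted frequencies, and (2.2) gives $\|\delta_{Q'}\|_k\lesssim\sqrt r$.

*Step 4: the two contributions.* By Lemmas 2.1 and 3.1(3), the average of $\mathbf A(Q')$ over $Q'\subset T$ is within $O(n^C2^{-\kappa r})$ of its mean in $L^2$. The vector $Z_T$ is the same for all these squares, and (4.5) removes the term containing $\alpha_n$. Therefore
$$4^{-m}\sum_{Q'}\mathbb E\,\mathbf A(Q')[Z_T]\le\theta(\tilde\sigma/\sigma)^{\pm1}+O(\theta n^{-1/2}).$$

Next let $A$ be the trace of the form $q\mapsto\mathbf A(Q')[0,q]$. It is bounded by a constant and has mean $2W_n$, so $\|A\|_{10/9}\lesssim\theta\sigma^{-9/10}$. Hölder's inequality gives
$$\mathbb E\big[\delta_{Q'}^2\,\mathbf A(Q')[0,JP_T]\big]\le\big\|\delta_{Q'}^2|P_T|^2\big\|_{10}\,\|A\|_{10/9}\lesssim\theta r\sigma^{-19/10}\lesssim\theta n^{-4/5}.$$
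The square root of the expected energy is a seminorm, so these two bounds imply (4.1).

Finally, if $m\le4r$, glue into the constant competitor $z$ and take $\psi=0$. The first contribution is then $\mathbb E\mathbf A(Q_n)[z]\le\theta$. The second is bounded as before, and $\tilde\sigma/\sigma=1+O(r/n)$. ∎

**Corollary 4.2.** *The sequence $\theta_n$ has a finite limit $\theta_\infty\ge1$, and $\sigma_n^2\sim v_n$.*

*Proof.* Take $n_0$ large and let $n_{i+1}=n_i+\lceil n_i^{3/4}\rceil$. Then $n_i\gtrsim i^4$, so $\varepsilon_i=n_i^{-2/5}$ is summable.

Iterating Proposition 4.1 with $\sigma=\sqrt{v_{n_i}}$ gives $U_n\lesssim\sqrt n$ and $W_n\lesssim1/\sqrt n$. Since $U_nW_n\ge1$, it follows that $\sigma_n\asymp\sqrt n$.

We may now apply the proposition with $(\theta,\sigma)=(\theta_n,\sigma_n)$. For $n_i\le n\le n'\le n_{i+1}$, it gives
$$\frac12\Big|\log\frac{\sigma_{n'}^2}{\sigma_n^2+v_{n'}-v_n}\Big|\le\log\frac{\theta_n}{\theta_{n'}}+C\varepsilon_i.\tag{4.6}$$
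In particular, the non-negative sequence $\log\theta_{n_i}$ decreases up to summable errors, so it converges. Convergence of the full sequence follows from (4.6).

Let $d_i$ be the right side of (4.6) for $(n,n')=(n_i,n_{i+1})$. Then $\sum d_i<\infty$, and
$$|\sigma_{n_{i+1}}^2-v_{n_{i+1}}|\le|\sigma_{n_i}^2-v_{n_i}|+Cd_in_i.$$
Kronecker's lemma gives $\sigma_{n_i}^2-v_{n_i}=o(n_i)$. One more use of (4.6) covers the intermediate values of $n$. ∎

### 4.3 Matching the upper and lower estimates

**Proposition 4.3.** *We have $\theta_\infty=1$, and hence $\alpha_n\to0$.*

*Proof.* On $Q_n$ we use the coordinates $(\sigma_n^{1/2}\mathbf e,\sigma_n^{-1/2}\mathbf g)$. This change preserves $\mathbf e\cdot\mathbf g$, the identities (3.2), and Lemma 3.1(4) and (5).

In these coordinates, let $\mathbf b$ and $\mathbf B(Q')$ be the matrices of $\mathbf a_b$ and $\mathbf A_b(Q')$ for $b=\bar h_{Q_n}$. A dyadic square $Q'\subset Q_n$ of side $2^{n-j}$ is said to have *depth* $j$. Corners have depth $n+1$, and for them we put $\mathbf B=\mathbf b$.

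*Step 1: bounds on subsquares.* Fix $j$, and let $Q'$ have depth $j$. Glue minimisers on the level-$(n-r)$ squares $Q''\subset Q'$. In the original coordinates, Lemma 3.1(1) and (3) give
$$\mathbf A_b(Q')[z]^{1/2}\le\big(\operatorname{avg}\mathbf A(Q'')[z]\big)^{1/2}+C|p|\big(\operatorname{avg}(\bar h_{Q''}-b)^2\big)^{1/2}.$$
When $|z|_{\sigma_n}=1$, the last term is $O(\sqrt{r/\sigma_n})$ in every $L^k$. Lemma 2.1 and Corollary 4.2 now yield
$$\mathbf B(Q')\le\bar{\mathbf B}_n+\epsilon_nI,\qquad\bar{\mathbf B}_n:=\theta_\infty I+\alpha_{n-r}\mathsf S,\qquad\|\epsilon_n\|_{32}\to0.\tag{4.7}$$
In particular, $\|\mathbf B(Q_n)\|_{32}\lesssim1$.

For an arbitrary depth $j$, apply this last bound at level $n-j$. At bounded levels and on corners, use the constant competitor instead. Changing the coordinates costs a power of $1+j$, since $\sigma_n/\sigma_{n-j}\lesssim\sqrt{1+j}$. By (2.2), so does changing the centring. Thus
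$$\|\mathbf B(Q')\|_{16}\lesssim(1+j)^C\qquad(0\le j\le n+1).$$
There are $4^j$ squares of depth $j$, so
$$\Xi_n:=\max_{j}\,2^{-j/4}\max_{Q'\text{ of depth }j}|\mathbf B(Q')|\quad\text{satisfies}\quad\sup_n\mathbb E\,\Xi_n<\infty.$$

For fixed $j$, the change of centring has size $O(1/\sigma_n)$ in the new coordinates. Hence $\mathbb E\operatorname{tr}\mathbf B(Q')\to4\theta_\infty=\operatorname{tr}\bar{\mathbf B}_n$. The non-negative matrix $\bar{\mathbf B}_n+\epsilon_nI-\mathbf B(Q')$ therefore tends to $0$ in $L^1$.

By a diagonal argument and Fatou's lemma, we can fix one environment and one subsequence with two properties:

- $\Xi_n$ is bounded;
- at every fixed depth, all the matrices $\mathbf B(Q')$ converge to the same limit $\bar{\mathbf B}=\theta_\infty I+\alpha\mathsf S$.

The rest of the proof is deterministic.

*Step 2: weak limits.* Let $Y$ be the minimiser on $Q_n$ with fixed data $z$. Let $Y'$ be glued from the minimisers with the same data at a fixed depth $j$. By the Euler–Lagrange equation,
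$$\langle(Y-Y')\cdot\mathbf b(Y-Y')\rangle_{Q_n}=\operatorname{avg}_{Q'}\mathbf B(Q')[z]-\mathbf B(Q_n)[z]\longrightarrow0.$$
By (3.2), the same holds for $(Y-Y')^*$. Both differences belong to $\mathcal P\times\mathcal S$ on each $Q'$. Lemma 3.1(4) and (5) then give
$$\langle Y\rangle_{Q'}\to z,\qquad\langle Y^*\rangle_{Q'}\to z^*:=\mathsf S\bar{\mathbf B}z.\tag{4.8}$$

*Step 3: div–curl.* Let $Z=(\nabla u,\mathbf g)$ be either $Y$ or $Y^*$, and let $(\bar p,\bar q)$ be its limit in (4.8). Rescale $Q_n$ to the unit square, and denote averaging over the squares of depth $j$ by a subscript $j$.

The energy of $Z$ is bounded, so Lemma 3.1(4) and the bound on $\Xi_n$ give $\|Z_j\|_{L^2}\lesssim2^{j/8}$. This includes $Z_{n+1}=Z$, because $\mathbf b^{-1}=\mathsf S\mathbf b\mathsf S$. For $f\in H^{1/4}$ we have
$$\int fZ=\int f_0Z_0+\sum_{j=1}^{n+1}\int(f_j-f_{j-1})Z_j,\qquad\|f-f_j\|_{L^2}\lesssim2^{-j/4}\|f\|_{H^{1/4}}.$$
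Hence $Z$ is bounded in the dual of $H^{1/4}$, and converges weakly there to $(\bar p,\bar q)$.

Extend $u$ bilinearly on faces and put $u_n(y)=2^{-n}u(2^ny)$. The gradient of $u_n$ has the same face averages as the lattice gradient, and no larger $L^2$ norm. It therefore obeys the same bound and has the same limit. After subtracting constants, $u_n$ is bounded in $H^{3/4}_{\rm loc}$, so it converges to $\bar p\cdot y$ strongly in $H^{1/4}_{\rm loc}$.

Take $\eta\in C_c^\infty((0,1)^2)$. The field $\mathbf g$ is orthogonal to the lattice gradient of $\eta u$. The lattice product rule produces an error $O(2^{-n}2^{n/4})$, so
$$\int\eta\,\nabla u\cdot\mathbf g=-\int u_n\nabla\eta\cdot\mathbf g+o(1)\longrightarrow\bar p\cdot\bar q\int\eta.$$

By (3.2), the left side is the same for $Y$ and for $Y^*$. Therefore $z\cdot\mathsf Sz=z^*\cdot\mathsf Sz^*$. Taking $z=(e_1,\pm e_1)$ gives $(\theta_\infty\pm\alpha)^2=1$. Both numbers $\theta_\infty\pm\alpha$ are positive by (3.3), so $\theta_\infty=1$. Finally, (3.3) gives $\alpha_n\to0$. ∎

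### 4.4 The Itô trick and proof of Theorem 1.2

We first make the dyadic grids stationary. Let $\zeta$ be an independent uniform pair of $2$-adic integers. Translate the environment by $\zeta\bmod2$, and the level-$n$ squares by $\zeta\bmod2^n$.

The resulting law $\mathbb Q$ is invariant under $\mathbb Z^2$. As the rates are doubly stochastic, it is also stationary for the environment and grids seen from the walk. Conditioning on $\zeta\equiv0\bmod2$, an event of probability $1/4$, recovers $\mathbb P$.

Write $\mathbf E$ for the annealed expectation under $\mathbb Q$. For vector fields, it includes the average over the four corners of a face.

The next estimate is the Itô trick used in [CKM26]; see also [KLO12, Chapter 2].

**Lemma 4.4.** *For every stationary square-integrable vector field $\mathbf f$,*
$$\mathbf E\sup_{t\le\tau}\Big|\int_0^t\operatorname{div}\mathbf f(X_{t'})\,dt'\Big|^2\lesssim\tau\,\mathbf E|\mathbf f|^2.$$

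*Proof.* Let $L_s=\operatorname{div}s\nabla$ be the symmetric part of the bounded operator $L$ on $L^2(\mathbb Q)$, and let $\mathcal D$ be its Dirichlet form. Add Dynkin's formulas for the process and for its time reversal. This expresses $2\int_0^tL_su$ through two martingales, each of variance $2\tau\mathcal D(u)$ at time $\tau$. By Doob's inequality,
$$\mathbf E\sup_{t\le\tau}\Big|\int_0^tL_su\Big|^2\lesssim\tau\mathcal D(u).$$
For $u=(\lambda-L_s)^{-1}\operatorname{div}\mathbf f$, we have $\lambda\mathbf Eu^2+\mathcal D(u)\lesssim\mathbf E|\mathbf f|^2$. Now let $\lambda\downarrow0$. ∎

*Proof of Theorem 1.2.* The order of $\sigma(\tau)$ is given by (2.6). Choose $n$ so that $N=n+2r$ satisfies $4^N\asymp\tau$. By (2.6) and Corollary 4.2, $\sigma:=\sigma_n\sim\sigma(\tau)$.

*Step 1: almost harmonic coordinates.* Fix a unit vector $p$. On each level-$n$ square $Q$, take the minimiser of $\mathbf A(Q)[p,\sigma p]$. Together these define stationary fields $\mathbf e=p+\nabla\phi$ and $\mathbf g$, which are linear in $p$. The function $\phi$ vanishes on the boundaries of the squares, and $\operatorname{div}\mathbf g=0$.

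Let $\bar h=\bar h_Q$ on $Q$, and put $\mathbf f=(s+(h-\bar h)J)\mathbf e-\mathbf g$. Lemma 3.1(2) and Proposition 4.3 give
$$\mathbf E|\mathbf f|^2\lesssim\sigma(\theta_n+\alpha_n-1)=o(\sigma),\qquad\mathbf E[\mathbf e\cdot s\mathbf e]=\sigma+\mathbf E[\mathbf e\cdot\mathbf f]\sim\sigma.\tag{4.9}$$
Lemma 3.1(3) also gives the rough bound
$$\big\|\langle|\mathbf e|^2\rangle_Q\big\|_k\lesssim n.\tag{4.10}$$

Set $\Phi(x)=p\cdot x+\phi(x)$. On each face, let $\tilde h$ be the value of $h_N$ at its centre. Since $J\mathcal P_0\subset\mathcal S_0$, the field $\bar hJ\nabla\phi$ has zero divergence. Hence
$$L\Phi=\operatorname{div}\big(\mathbf f+(\bar h-\tilde h)Jp\big)+\operatorname{div}(\tilde hJp).$$
By (2.2), $\mathbf E(\bar h-\tilde h)^2\lesssim r=o(\sigma)$. The last term involves only differences of $\tilde h$ between neighbouring faces, so its $L^2$ norm is $O(2^{-N})=O(\tau^{-1/2})$. Lemma 4.4 and stationarity give
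$$\mathbf E\sup_{t\le\tau}\Big|\int_0^tL\Phi(X_{t'})\,dt'\Big|^2=o(\tau\sigma).\tag{4.11}$$

*Step 2: the martingale.* Let
$$M_t=\Phi(X_t)-\Phi(0)-\int_0^tL\Phi(X_{t'})\,dt'.$$
Its predictable bracket is $\int_0^t\gamma(X_{t'})\,dt'$, where $\gamma(x)=\sum_yc(x,y)(\Phi(y)-\Phi(x))^2$. By (4.9),
$$\mathbf E\gamma=2\,\mathbf E[\mathbf e\cdot s\mathbf e]\sim2\sigma.$$

Let $\bar\gamma$ be the average of $\gamma$ over the sites of each half-open level-$(n+r)$ square. Apply Lemma 2.1 to the level-$n$ averages of $\gamma$, using (4.10). This gives $\|\bar\gamma-\mathbf E\gamma\|_2\to0$.

Effective resistances in a square of side $R$ are $O(\log R)$. A function on such a square with zero sum and $\ell^1$ norm $a$ is therefore the divergence of a flow of energy $O(a^2\log R)$. Taking the flow of least energy in each square, we obtain $\gamma-\bar\gamma=\operatorname{div}\mathbf f'$ with $\mathbf f'$ stationary and
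$$\mathbf E|\mathbf f'|^2\lesssim n^34^{n+r}=o(\tau).$$
Lemma 4.4 now shows that $\langle M\rangle_{\tau t}/(2\tau\sigma)\to t$ in $L^2$, uniformly for $t\le1$.

By (4.10), the jumps of $M$ satisfy
$$\mathbf E\sum_{t\le\tau}|\Delta M_t|^4\lesssim\tau\,\mathbf E|\mathbf e|^4\lesssim\tau4^nn^2=o(\tau^2).$$
Every sequence $\tau\to\infty$ has a subsequence along which the bracket and jump conditions hold in almost every environment. We then apply the martingale invariance principle [EK86, Theorem 7.1.4], polarising in $p$. It gives the Brownian limit, in $\mathbb Q$-probability, for the vector martingale divided by $\sqrt{2\tau\sigma}$.

*Step 3: removing the corrector.* The resistance bound and (4.10) give $\|\max_Q|\phi|\|_4\lesssim n2^n$. The disc of radius $n\sqrt\tau$ meets $O(n^216^r)$ level-$n$ squares, so
$$\Big\|\max_{|x|\le n\sqrt\tau+1}|\phi(x)|\Big\|_4\lesssim n^{3/2}2^{n+r}=o(\sqrt\tau).$$
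Now use the decomposition
$$p\cdot X_t=M_t+\int_0^tL\Phi(X_{t'})\,dt'+\phi(0)-\phi(X_t).$$
Evaluated at the exit time of the disc, it shows that the walk remains in the disc until time $\tau$ with probability tending to one. With (4.11), this gives $\sup_{t\le\tau}|p\cdot X_t-M_t|=o(\sqrt{\tau\sigma})$ in probability. The invariance principle follows under $\mathbb Q$, and hence under $\mathbb P$.

Finally, stationarity gives $\mathbf E\phi(X_\tau)^2=\mathbf E\phi(0)^2=o(\tau)$. Therefore
$$\mathbf E(p\cdot X_\tau)^2\sim\mathbf EM_\tau^2\sim2\tau\sigma.$$
Together with convergence in law, this makes $|X_\tau|^2/(\tau\sigma)$ uniformly integrable under the annealed law associated with $\mathbb Q$. The same is then true for $\mathbb P$, and the asymptotics of the mean square displacement follow. ∎

## Appendix A Six-vertex and domino flows

We now prove Theorem 1.3.

**The two height functions.** Let $h^D$ be the dimer height function with increments $\pm(\mathbf 1_{\rm dimer}-\frac14)$. The height function of the domino walk is $4h^D$. The dimer measure is invariant under all lattice symmetries and gives each edge probability $1/4$, so (A1) holds for this walk.

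We recall the standard map to the six-vertex model [FS06]. Call every other face of the dimer lattice, in a chessboard pattern, a *cell*. Each site belongs to two cells, and its dimer lies in one of them. Draw an arrow through the site, pointing towards that cell if the site is white and away from it if the site is black.

The cells form a rotated square lattice, on which these arrows satisfy the ice rule. One of the two $c$-vertices has two preimages, and each other vertex type has one. The two $c$-types are equally numerous on a torus, so the weights are equivalent to $(1,1,\sqrt2)$.

Taking the torus limit [KOS06] gives our six-vertex environment, which satisfies (A1) by symmetry. Its height function $h^V$ is, up to sign, $2h^D$ restricted to the faces that are not cells.

**Conditions (A2) and (A4).** A row of parallel six-vertex edges corresponds to a diagonal line of sites of one colour. Let $\omega_x$ indicate that the site $x$ is matched towards a given side of this line. The increments of $h^V$ along the row are $2\omega_x-1$, up to a common sign.

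By [Ken97], the probability that the edges $(w_i,b_i)$ are all present is $\det[K(w_i,b_i)K^{-1}(b_i,w_j)]$. In diagonal coordinates, the Kasteleyn operator $K$ has symbol $(1+z)+(1-z)z'$, the two summands corresponding to the two sides of the line. Summing over the choices of $b_i$ shows that $\omega$ is determinantal, with symbol
$$\oint_{|z'|=1}\frac{1+z}{(1+z)+(1-z)z'}\,\frac{dz'}{2\pi iz'}=\mathbf 1\{|1+z|>|1-z|\}.$$
Thus $\omega$ is the discrete sine process. Its kernel is the projection $\Pi(x,y)=\sin(\pi(x-y)/2)/(\pi(x-y))$, and
$$\operatorname{Var}\sum_xf(x)\omega_x=\tfrac12\sum_{x,y}(f(x)-f(y))^2\,\Pi(x,y)^2.\tag{A.1}$$

For the indicator of an interval of length $R$, this equals $\pi^{-2}\log R+O(1)$. Hence $\sigma(\tau)^2\sim\pi^{-2}\log\tau$ for the six-vertex walk.

For a projection kernel, the $k$-th cumulant of $\sum f(x)\omega_x$, with $k\ge2$, is bounded by $C_k\|f\|_\infty^{k-2}$ times the variance. This is the commutator estimate of [BD14] applied to the cumulant formula of [Sos00].

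Write the test function in (A2) as $\varphi=\partial_1f_1+\partial_2f_2$ with $f_i\in C_c^\infty$. Integration by parts expresses $\int h^V(z+Ry)\varphi(y)\,dy$ as a bounded mixture of centred row and column statistics. Their test functions have Lipschitz constant $O(1/R)$ and support of length $O(R)$. By (A.1) their variances are bounded, and so are all their moments. This proves (A2) for $h^V$.

Up to a similarity of the plane and a bounded error, $4h^D$ equals $\pm2h^V$. So (A2) holds for the domino walk as well. Once (A3) is established, (2.4) shows that the variance asymptotics do not depend on direction. This gives $\sigma(\tau)^2\sim4\pi^{-2}\log\tau$ for the domino walk.

**Condition (A3).** It suffices to treat the dimers. By [BP93], they are obtained from the uniform spanning tree on $2\mathbb Z^2$ and its dual, which is also a uniform spanning tree. Both trees have one end, and each tree vertex is matched with the midpoint of its first edge towards infinity.

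We use two facts about these trees.

1. For $\ell,\lambda\ge1$, outside an event of probability $C\lambda^{-\kappa}$, all vertices of $B(0,\ell)$ are joined by the tree inside $B(0,\lambda^2\ell)$. Indeed, with that probability the intrinsic ball of radius $\lambda\ell^{5/4}$ contains the first disc and is contained in the second. This is [BM11, Theorem 1.1], with the growth function identified in [Law14].
2. The edge indicators are negatively associated, and $-\mathrm{Cov}(\mathbf 1_e,\mathbf 1_{e'})$ is the square of the transfer current between $e$ and $e'$ [LP16, Chapter 4]. In $\mathbb Z^2$ this square is $O(\operatorname{dist}(e,e')^{-4})$.

The orientation of a tree edge can be read from the other tree. Close the edge crossing it into a cycle using the other tree; the tree edge then points out of this cycle. By fact 1, the dimers in a disc of radius $\ell$ therefore agree, outside an event of probability $C(\ell/\ell')^\kappa$, with a function of the unoriented tree in the concentric disc of radius $\ell'$.

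Now let $F,F'$ be $[0,1]$-valued functions of the tree in two discs of radius $\ell'$, whose centres are at distance $R\ge10\ell'$. Let $N,N'$ count the tree edges in these discs. The functions $N\pm F$ and $N'\pm F'$ are increasing. As in Newman's inequality [New84], fact 2 gives
$$|\mathrm{Cov}(F,F')|\le-\mathrm{Cov}(N,N')\lesssim(\ell'/R)^4.$$
Choosing $\ell'=\sqrt{\ell R}$ proves (A3), which is trivial when $R/\ell$ is bounded. Theorem 1.3 now follows from Theorem 1.2. ∎

## References

- [ABK24] S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
- [AK24] S. Armstrong, T. Kuusi. Renormalization group and elliptic homogenization in high contrast. arXiv:2405.10732.
- [AS16] S. Armstrong, C. Smart. Quantitative stochastic homogenization of convex integral functionals. *Ann. Sci. Éc. Norm. Supér.* 49 (2016).
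- [BD14] J. Breuer, M. Duits. The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles. *Adv. Math.* 265 (2014).
- [BG90] J.-P. Bouchaud, A. Georges. Anomalous diffusion in disordered media. *Phys. Rep.* 195 (1990).
- [BM11] M. Barlow, R. Masson. Spectral dimension and random walks on the two dimensional uniform spanning tree. *Comm. Math. Phys.* 305 (2011).
- [BP93] R. Burton, R. Pemantle. Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances. *Ann. Probab.* 21 (1993).
- [CG94] A. Cherkaev, L. Gibiansky. Variational principles for complex conductivity, viscoelasticity, and similar problems in media with complex moduli. *J. Math. Phys.* 35 (1994).
- [CHT22] G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. *Ann. Probab.* 50 (2022).
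- [CKM26] G. Cannizzaro, T. Klose, Q. Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945.
- [CMOW25] G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. *Ann. Probab.* 53 (2025).
- [CMT25] G. Cannizzaro, Q. Moulard, F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.
- [DHLRR22] H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi, G. Ray. Logarithmic variance for the height function of square-ice. *Comm. Math. Phys.* 396 (2022).
- [EK86] S. Ethier, T. Kurtz. *Markov Processes: Characterization and Convergence*. Wiley, 1986.
- [FP94] A. Fannjiang, G. Papanicolaou. Convection enhanced diffusion for periodic flows. *SIAM J. Appl. Math.* 54 (1994).
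- [FS06] P. Ferrari, H. Spohn. Domino tilings and the six-vertex model at its free-fermion point. *J. Phys. A* 39 (2006).
- [Ken97] R. Kenyon. Local statistics of lattice dimers. *Ann. Inst. H. Poincaré Probab. Statist.* 33 (1997).
- [KLO12] T. Komorowski, C. Landim, S. Olla. *Fluctuations in Markov Processes*. Springer, 2012.
- [KOS06] R. Kenyon, A. Okounkov, S. Sheffield. Dimers and amoebae. *Ann. of Math.* 163 (2006).
- [KT17] G. Kozma, B. Tóth. Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices. *Ann. Probab.* 45 (2017).
- [Law14] G. Lawler. The probability that planar loop-erased random walk uses a given edge. *Electron. Commun. Probab.* 19 (2014).
- [LP16] R. Lyons, Y. Peres. *Probability on Trees and Networks*. Cambridge University Press, 2016.
- [LTV18] S. Ledger, B. Tóth, B. Valkó. Random walk on the randomly-oriented Manhattan lattice. *Electron. Commun. Probab.* 23 (2018).
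- [Mou26] Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
- [New84] C. Newman. Asymptotic independence and limit theorems for positively and negatively dependent random variables. In *Inequalities in Statistics and Probability*, IMS, 1984.
- [Ngu26] T.-M. Nguyen. Superdiffusivity of random walks on the three-dimensional randomly oriented Manhattan lattice. arXiv:2608.21701.
- [Sos00] A. Soshnikov. The central limit theorem for local linear statistics in classical compact groups and related combinatorial identities. *Ann. Probab.* 28 (2000).
- [Tót18] B. Tóth. Diffusive and super-diffusive limits for random walks and diffusions with long memory. *Proc. ICM 2018*.
- [TV12] B. Tóth, B. Valkó. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. *J. Stat. Phys.* 147 (2012).
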